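\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PSL}{\mathrm{PSL}_2(\C)}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\dist}{\mathrm{dist}}

\title{Almost every multicurve is Schottky}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be a non-elementary representation of a closed surface group into $\PSL$ which is not a pentagon representation. It is known that $\rho$ is Schottky on the pieces of some pants decomposition. We prove that $\rho$ is Schottky on the pieces of almost every multicurve of any prescribed topological type. In particular, cutting along a single curve suffices. This follows from a zero-one law: the measured laminations along which a representation is quasi-isometric form an open set, which is empty or has full Thurston measure.
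\end{abstract}

\section{Introduction}

Throughout, $\Sigma$ is a closed oriented surface of genus $g\geqslant 2$, with fundamental group $\Gamma$ and mapping class group $\Mod$. We fix a hyperbolic structure $X_0=\Gamma\backslash\HH^2$ on $\Sigma$. A \emph{multicurve} is a non-empty union of disjoint simple closed geodesics of $X_0$.

Gallo, Kapovich and Marden \cite{GKM} studied which representations $\Gamma\to\PSL$ are holonomies of complex projective structures. Their method is to cut the surface into pieces on which the representation is discrete and faithful.

\begin{defn}
A multicurve $\gamma$ is \emph{Schottky} for $\rho:\Gamma\to\PSL$ if, for every component $Y$ of $\Sigma\setminus\gamma$, the restriction of $\rho$ to $\pi_1(Y)$ is an isomorphism onto a Schottky group.
\end{defn}

Le Fils \cite{LF} found a family of exceptions in genus $2$. In that genus $\Gamma$ is the subgroup of even words in $\langle q_1,\dots,q_6\mid q_i^2,\ q_1\cdots q_6\rangle$. A non-elementary representation of $\Gamma$ is a \emph{pentagon representation} if it has an extension to this larger group whose kernel contains exactly one $q_i$. Such a representation has an element of order $2$ in its image, and it does not lift to $\SL$ \cite[Proposition 3.1]{LF}.

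\begin{theo}[{\cite[Theorem 1.4]{LF}, after \cite{GKM}}]\label{known}
Some pants decomposition is Schottky for $\rho$ if and only if $\rho$ is neither elementary nor a pentagon representation.
\end{theo}

Detcherry, Le Fils and Santharoubane \cite[Proposition 2.2]{DLS} later observed that the construction can produce any dual graph containing a one-edge loop. In these works the decomposition is built by carefully chosen Dehn twists. We show that the pieces can be as large as one likes, and that almost any choice works.

\begin{theo}\label{count}
Suppose that $\rho:\Gamma\to\PSL$ is neither elementary nor a pentagon representation. For every multicurve $\gamma_0$,
\[
\lim_{R\to\infty}\frac{\#\{\gamma\in\Mod\cdot\gamma_0:\ \ell_{X_0}(\gamma)\leqslant R,\ \gamma\text{ is Schottky for }\rho\}}{\#\{\gamma\in\Mod\cdot\gamma_0:\ \ell_{X_0}(\gamma)\leqslant R\}}=1.
\]
This remains true if the Schottky groups are required to be classical. For the other representations, no multicurve is Schottky.
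\end{theo}

Thus for almost every non-separating curve $c$, the representation $\rho$ maps $\pi_1(\Sigma\setminus c)$ isomorphically onto a classical Schottky group of rank $2g-1$. One cannot cut less, since $\Gamma$ is not free. Nor can one replace ``almost every'' by ``every'': if a simple closed curve is not sent to a loxodromic element, then no multicurve disjoint from it is Schottky.

Theorem \ref{count} comes from a statement on the space $\PML$ of projective measured laminations. For $\xi\in\PML$, let $K_\xi\subset T^1X_0$ be the union of the complete geodesics that do not cross the support of $\xi$ transversally. It is compact and invariant under the geodesic flow.

\begin{defn}\label{deflam}
A lamination $\xi\in\PML$ is \emph{Schottky} for $\rho$ if there are a $\rho$-equivariant Lipschitz map $f:\HH^2\to\HH^3$ and $\alpha,\beta>0$ such that
\[d(f(x),f(y))\geqslant\alpha\, d(x,y)-\beta\]
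whenever $x$ and $y$ lie on the same lift of a geodesic of $K_\xi$. We write $U_\rho\subset\PML$ for the set of these laminations.
\end{defn}

The choice of $f$ is irrelevant, and for multicurves the two definitions agree (Lemma \ref{open}).

\begin{theo}\label{main}
The set $U_\rho$ is open. It is empty if $\rho$ is elementary or a pentagon representation. Otherwise it has full Thurston measure.
\end{theo}

Let $\ell_\rho(c)$ be the translation length of $\rho(c)$. Following Ghazouani and Martin-Baillon \cite{GMB}, call \emph{spectrum} of $\rho$ the set of limits in $\PML$ of simple closed curves $c_n$ with $\ell_\rho(c_n)/\ell_{X_0}(c_n)\to0$. For the one-holed torus, related sets were studied in \cite{Bow,TWZ}. It is conjectured in \cite{GMB} that, on a closed surface, the spectrum of a generic $\mathrm{SL}_2(\R)$-representation has empty interior and a transverse Cantor structure. We obtain the first of these properties in a stronger form, with no genericity assumption.

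\begin{cor}\label{spectrum}
The spectrum of every non-elementary representation $\Gamma\to\SL$ is nowhere dense and has measure zero.
\end{cor}

Here is a consequence in group theory.

\begin{cor}\label{free}
A homomorphism from $\Gamma$ onto a non-abelian free group is injective on $\pi_1(\Sigma\setminus c)$ for almost every non-separating curve $c$, in the sense of Theorem~\ref{count}.
\end{cor}

Our method gives no rate of convergence in Theorem \ref{count}, and it does not address the Cantor structure of the spectrum.

The openness of $U_\rho$ is a familiar stability property of quasi-geodesics (compare \cite{Thu,Min}). Together with Theorem \ref{known}, which we use as an input, it already yields some Schottky curves. The difficulty is the statement on the measure. To prove it we follow $\rho$ along a typical Teichm\"uller geodesic, and show that the energy of the equivariant harmonic map grows exponentially. This uses an inequality of Kim, Wan and Zhang \cite{KWZ}, which refines one of Toledo \cite{Tol}, in the way Forni \cite{For} uses the subharmonicity of the Hodge norm. Exponential growth prevents the representation from being too close, relative to its size, to an algebraic set of degenerate representations. Away from this set, one of finitely many open sets of laminations is Schottky. A version of Hopf's argument concludes.

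Section \ref{s2} contains the basic properties of $U_\rho$. In Section \ref{s3} we find Schottky laminations for large representations. Section \ref{s4} is about the energy. We prove Theorem \ref{main} in Section \ref{s5}, and the other statements in Section \ref{s6}.

\section{Schottky laminations}\label{s2}

\subsection{Notation}

View $\Sigma$ as a $4g$-gon with opposite sides identified. The loops $x_1,\dots,x_{2g}$ through the centre and the midpoints of opposite sides generate $\Gamma$, and any two of them cross exactly once. Hence the finite set
\[\mathcal C=\{x_i\}\cup\{x_ix_j: i<j\}\]
consists, up to free homotopy, of non-separating simple closed curves. Put $S=\{x_i^{\pm1}\}$. For a representation $\sigma$ and $y\in\HH^3$, set
\[|\sigma|_y=\max_{s\in S}d(y,\sigma(s)y),\qquad J(\sigma)=\inf_y|\sigma|_y,\qquad L(\sigma)=1+J(\sigma).\]
Fix $p\in\HH^2$, and let $o\in\HH^3$ be the point fixed by $\mathrm{PSU}_2$. The letter $C$ denotes positive constants, which may change from line to line. Geodesic coning over a one-vertex triangulation of $\Sigma$ gives, for any $\sigma$ and $y$, a $\sigma$-equivariant $C|\sigma|_y$-Lipschitz map $f:\HH^2\to\HH^3$ with $f(p)=y$.

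For $\phi\in\Mod$ we write $\sigma\phi$ for $\sigma\circ\phi_*$, which is defined up to conjugacy. A lift of $\phi$ is a quasi-isometry of $\HH^2$, and its boundary map preserves the crossing of geodesics. Therefore
\begin{equation}\label{equiv}
U_{\sigma\phi}=\phi^{-1}U_\sigma .
\end{equation}

\subsection{Openness}

\begin{lemma}\label{stab}
Let $K\subset T^1X_0$ be compact and invariant, and let $k,\alpha,\beta>0$. There are an open neighbourhood $N$ of $K$ and $\alpha',\beta'>0$ with the following property. Suppose that $L\geqslant1$, and that $f:\HH^2\to\HH^3$ is $kL$-Lipschitz and satisfies
\begin{equation}\label{qg}
d(f(x),f(y))\geqslant L\,(\alpha\,d(x,y)-\beta)
\end{equation}
along the lifts of the geodesics of $K$. Then $f$ satisfies \eqref{qg}, with constants $\alpha',\beta'$, along the lifts of the complete geodesics contained in $N$.
\end{lemma}

\begin{proof}
Divide the metric of $\HH^3$ by $L$. Its triangles remain $1$-slim. By the local-to-global principle \cite[Chapter 3]{CDP}, there are $R,\alpha',\beta'$, depending only on $k,\alpha,\beta$, such that a $k$-Lipschitz path satisfying the lower bound with constants $(\alpha,\beta+2k)$ on intervals of length $R$ satisfies it globally with constants $(\alpha',\beta')$. Take for $N$ the set of vectors whose geodesic stays, for a time $R$, at distance less than $1$ from a geodesic of $K$ in the universal cover.
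\end{proof}

\begin{lemma}\label{open}
\begin{enumerate}
\item If $N\subset T^1X_0$ is open, then $\{\xi: K_\xi\subset N\}$ is open in $\PML$.
\item The set $U_\rho$ is open, and the constants of Definition \ref{deflam} can be chosen locally uniformly on it.
\item A multicurve lies in $U_\rho$ if and only if it is Schottky for $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\xi_n\to\xi$, every leaf of $\xi$ is a limit of leaves of $\xi_n$. Crossing is an open condition, so a limit of vectors of $K_{\xi_n}$ lies in $K_\xi$. This proves (1), and (2) follows by Lemma \ref{stab}.

Let $\gamma$ be a multicurve. The lifts of the geodesics of $K_\gamma$ are the complete geodesics contained in the closure $\tilde Y$ of a lift of a component $Y$ of $\Sigma\setminus\gamma$. The convex set $\tilde Y$ is quasi-isometric to the Cayley tree of $\pi_1(Y)$. Hence any two of its points are within bounded distance of a complete geodesic of $\tilde Y$. So $\gamma\in U_\rho$ if and only if each $\pi_1(Y)$ is quasi-isometrically embedded in $\HH^3$ by its orbit map. This means that $\rho_{|\pi_1(Y)}$ is faithful and convex cocompact, and the free convex cocompact Kleinian groups are exactly the Schottky groups \cite{Mask}.
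\end{proof}

\section{Large representations}\label{s3}

\subsection{Loxodromic curves}

\begin{lemma}\label{lox}
\begin{enumerate}
\item There are $\kappa,L_1>0$ such that $\max_{c\in\mathcal C}\ell_\sigma(c)\geqslant\kappa L(\sigma)$ whenever $L(\sigma)\geqslant L_1$.
\item For every $\epsilon>0$ there are $\kappa_\epsilon>0$ and a finite set $\mathcal C_\epsilon$ of simple closed curves such that $\max_{c\in\mathcal C_\epsilon}\ell_\sigma(c)\geqslant\kappa_\epsilon J(\sigma)$ whenever $J(\sigma)\geqslant\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, rescaling a sequence of counterexamples gives an action of $\Gamma$ on an $\R$-tree, without global fixed point, in which every element of $\mathcal C$ has translation length zero \cite{Bes,Pau}. This contradicts Serre's lemma: if all the $x_i$ and $x_ix_j$ have fixed points in a tree, then so does $\Gamma$.

For (2), we may assume by (1) that $L(\sigma)\leqslant L_1$, and after conjugating that $|\sigma|_o\leqslant L_1$. As $J$ is upper semicontinuous, the set $\{|\sigma|_o\leqslant L_1,\ J(\sigma)\geqslant\epsilon\}$ is compact. Translation lengths are continuous, so it suffices to find one loxodromic simple closed curve for each $\sigma$ with $J(\sigma)>0$.

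If $\sigma$ is non-elementary, such a curve exists by \cite[Corollary 1.5]{LF}. If $\sigma$ is elementary, it fixes no point of $\HH^3$, so it fixes a point at infinity or preserves a geodesic. In the first case some $\sigma(x_i)$ is loxodromic. Indeed, otherwise $|\sigma|_y\to0$ as $y$ tends to the fixed point along a ray. In the second case, apply Serre's lemma to the action on the geodesic.
\end{proof}

\subsection{Spiralling laminations}

The next construction is Thurston's spinning \cite{Thu}.

\begin{lemma}\label{spin}
For each $c\in\mathcal C$ there is a geodesic lamination $\Lambda_c$, made of $c$ and finitely many leaves spiralling onto $c$ at both ends, such that every neighbourhood of $T^1\Lambda_c$ contains $K_\gamma$ for some multicurve $\gamma$.
\end{lemma}

\begin{proof}
Cut $\Sigma$ along $c$. The resulting surface has positive genus and two boundary components. Choose a system of disjoint essential arcs cutting it into hexagons and containing, for each boundary component, an arc with both ends on that component. The total number of endpoints is even. By adding parallel copies of one of these two arcs, we can therefore arrange that both components carry the same number of endpoints.

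Joining the endpoints across $c$ gives a system of disjoint curves in minimal position with $c$. The geodesic representatives $\gamma_n$ of its images under the $n$-th power of the Dehn twist along $c$ converge in the Hausdorff topology to the lamination $\Lambda_c$ obtained by spinning the arcs around $c$. The complementary regions of $\Lambda_c$ are ideal triangles. A limit of geodesics of $K_{\gamma_n}$ does not cross $\Lambda_c$, so it is a leaf of $\Lambda_c$.
\end{proof}

Choose a lift $l$ of each spiralling leaf of each $\Lambda_c$. It joins the repelling point of an element $a_l\in\Gamma$ to the attracting point of an element $b_l\in\Gamma$. These two elements are conjugate to $c^{\pm1}$, do not commute, and lie in the same conjugate of $\pi_1(\Sigma\setminus c)$. Taking the product over this finite set of leaves, define
\[F(\sigma)=\prod_l\big(\Tr[\sigma(a_l),\sigma(b_l)]-2\big).\]
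The trace of a commutator does not depend on the lifts to $\SL$. So $F$ is a conjugacy invariant regular function on $\mathcal R=\mathrm{Hom}(\Gamma,\PSL)$.

\begin{prop}\label{crit}
For every $M>0$ there are non-empty open sets $V_c\subset\PML$, indexed by $c\in\mathcal C$, with the following property. If $L(\sigma)\geqslant L_1$ and $|F(\sigma)|\geqslant e^{-ML(\sigma)}$, then $U_\sigma$ contains one of the $V_c$.
\end{prop}

\begin{proof}
In this proof the constants depend on $M$ but not on $\sigma$. Put $L=L(\sigma)$ and conjugate so that $|\sigma|_o\leqslant L$. Let $f$ be equivariant and $CL$-Lipschitz, with $f(p)=o$. Choose $c\in\mathcal C$ with $\ell_\sigma(c)\geqslant\kappa L$. Then $f$ satisfies \eqref{qg}, with uniform constants, along the lifts of $c$. We show that it does so along each chosen leaf $l$ of $\Lambda_c$.

Let $A,B\in\SL$ lift $\sigma(a_l),\sigma(b_l)$. Their norms are at most $e^{CL}$. Every factor of $F(\sigma)$ has modulus at most $e^{CL}$, so every factor has modulus at least $e^{-CL}$. Hence
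\[|\det(AB-BA)|=|\Tr[A,B]-2|\geqslant e^{-CL}.\]
If $v,w$ are unit eigenvectors of $A,B$, with eigenvalues $\lambda,\lambda'$, then
\[(AB-BA)v=(A-\lambda)(B-\lambda')(v-w).\]
It follows that $\|v-w\|\geqslant e^{-CL}$ for all such $v,w$. The repelling point $A^-$ and the attracting point $B^+$ thus make a visual angle at least $e^{-CL}$ at $o$. In terms of Gromov products based at $o$, this reads $(A^-|B^+)\leqslant CL$.

For $m,n\geqslant0$ we have $(A^{-m}o|A^-)\geqslant m\kappa L$ and $(B^no|B^+)\geqslant n\kappa L$. By hyperbolicity,
\[\min\{m\kappa L,\ (A^{-m}o|B^no),\ n\kappa L\}\leqslant CL.\]
The middle term is also at most $CL\min(m,n)$. So it is at most $CL$ in all cases, and
\[d(A^{-m}o,B^no)\geqslant(m+n)\kappa L-CL.\]
Moreover $d(B^mo,B^no)\geqslant|m-n|\kappa L$, and likewise for $A$. The sequence $\dots,a_l^{-2}p,a_l^{-1}p,p,b_lp,b_l^2p,\dots$ is a quasi-geodesic at bounded Hausdorff distance from $l$. Hence \eqref{qg} holds along $l$ with uniform constants.

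By equivariance, \eqref{qg} holds along all lifts of leaves of $\Lambda_c$. Lemma \ref{stab} gives a neighbourhood $N$ of $T^1\Lambda_c$ which is independent of $\sigma$. The set $V_c=\{\xi:K_\xi\subset N\}$ is contained in $U_\sigma$. It is open by Lemma \ref{open} and non-empty by Lemma \ref{spin}.
\end{proof}

\subsection{Degenerate representations}

Define
\[Z=\{\sigma\in\mathcal R: F(\sigma\phi)=0\text{ for all }\phi\in\Mod\}.\]
This algebraic set contains the trivial representation. It is invariant under conjugation and under the automorphisms of $\Gamma$ that represent mapping classes.

\begin{lemma}\label{notZ}
If $U_\rho\neq\emptyset$, then $\rho\notin Z$.
\end{lemma}

\begin{proof}
The open set $U_\rho$ contains the attracting point of a pseudo-Anosov class. A large power $\phi$ of this class sends every curve of $\mathcal C$ into $U_\rho$. Each $c\in\mathcal C$ is then Schottky for $\rho\phi$. So $a_l$ and $b_l$ are sent to non-commuting elements of a Schottky group. Such elements have no common fixed point, so the trace of their commutator is not $2$. Thus $F(\rho\phi)\neq0$.
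\end{proof}

Embed $\PSL$ in $M_3(\C)$ by the adjoint representation, so that the operator norm of $h$ is $e^{d(o,ho)}$. Then $\mathcal R$ is an algebraic subset of $M_3(\C)^S$, which we equip with the maximum of the operator norms. For $\sigma\notin Z$ put
\[D(\sigma)=\max\{0,-\log\dist(\sigma,Z)\}.\]
This is not a conjugacy invariant. We say that $\sigma$ is \emph{centred} if $|\sigma|_o\leqslant7L(\sigma)$.

\begin{prop}\label{finite}
For every $M>0$ there are $L_2>0$ and a finite family $\mathcal V$ of non-empty open subsets of $\PML$ with the following property. If $\sigma\notin Z$ is centred, $L(\sigma)\geqslant L_2$ and $D(\sigma)\leqslant ML(\sigma)$, then $U_\sigma$ contains a member of $\mathcal V$.
\end{prop}

\begin{proof}
By Noetherianity, $Z$ is defined in $\mathcal R$ by finitely many equations $F(\sigma\phi_j)=0$. We use the global \L ojasiewicz inequality \cite{JKS}: if polynomials $P_1,\dots,P_k$ on $\C^n$ have common zero set $Z\neq\emptyset$, there are $b,C>0$ such that
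\[\max_j|P_j(z)|\geqslant C^{-1}\min\{1,\dist(z,Z)\}^b\,(1+\|z\|)^{-b}.\]
Apply it to these equations together with those of $\mathcal R$. Since $\|\sigma\|\leqslant e^{7L(\sigma)}$, we get $|F(\sigma\phi_j)|\geqslant e^{-M'L(\sigma)}$ for some $j$, where $M'$ depends only on $M$. The ratios $L(\sigma\phi_j)/L(\sigma)$ lie between two positive constants. So for $L_2$ large, Proposition \ref{crit} applies to $\sigma\phi_j$ with a constant depending only on $M$. By \eqref{equiv}, we can take for $\mathcal V$ the family of the sets $\phi_jV_c$.
\end{proof}

We now control how $D$ changes under a mapping class.

\begin{lemma}\label{centre}
For every $\sigma$ there is $h\in\PSL$ with $d(o,ho)\leqslant|\sigma|_o+3$ such that $h^{-1}\sigma h$ is centred.
\end{lemma}

\begin{proof}
Put $L=L(\sigma)$. We need a point $y=ho$ with $|\sigma|_y\leqslant7L$. Choose $z$ with $|\sigma|_z\leqslant L$. If $d(o,z)\leqslant|\sigma|_o+3$, take $y=z$. Otherwise let $y\in[o,z]$ be at distance $|\sigma|_o+3$ from $o$.

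Let $s\in\sigma(S)$. The point $y$ is within $2$ of another side of the quadrilateral $(o,z,sz,so)$, and this side is not $[o,so]$. If it is $[z,sz]$, then $d(y,z)\leqslant L+2$, so $d(y,sy)\leqslant3L+4$. Otherwise $y$ is within $2$ of some $y'\in[so,sz]$. The distances from $y'$ and from $sy$ to $sz$ then differ by at most $L+2$, so $d(y,sy)\leqslant L+4$.
\end{proof}

Let $\mathcal T$ be Teichm\"uller space, with the Teichm\"uller metric $d_{\mathcal T}$.

\begin{prop}\label{step}
If $\sigma\notin Z$ is centred and $d_{\mathcal T}(X_0,\phi X_0)\leqslant r$, then $\sigma\phi$ has a centred representative $\sigma'$ with
\[D(\sigma')\leqslant D(\sigma)+Ce^{4r}L(\sigma),\]
where $C$ is independent of $\sigma$, $\phi$ and $r$.
\end{prop}

\begin{proof}
The class $\phi$ contains an $e^{2r}$-quasiconformal map of $X_0$. Choose a lift that moves $p$ by at most the diameter of $X_0$, and let $\psi$ be the induced automorphism of $\Gamma$. A $k$-quasiconformal homeomorphism of $\HH^2$ sends points at distance $t$ to points at distance at most $k(t+\log4)$ \cite[Theorem 5.1]{EMM}. Hence the elements $\psi^{\pm1}(s)$, for $s\in S$, have word length at most $n=Ce^{2r}$.

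Put $L=L(\sigma)$. Lemma \ref{centre} gives a centred $\sigma'=h^{-1}(\sigma\circ\psi)h$ with $d(o,ho)\leqslant10nL$. Note that $|\sigma'|_o\leqslant7L(\sigma')\leqslant7nL$. We may assume that $\epsilon=\dist(\sigma',Z)<1$. Let $\tau'\in Z$ realize this distance, and put $\tau=h(\tau'\circ\psi^{-1})h^{-1}\in Z$. The matrices $\sigma'(s)$ and $\tau'(s)$ have norm at most $2e^{7nL}$. Comparing products of at most $n$ of them, we obtain
\[\dist(\sigma,Z)\leqslant\|\sigma-\tau\|\leqslant e^{20nL}\,n\,(2e^{7nL})^n\,\epsilon\leqslant e^{Cn^2L}\epsilon .\]
Take logarithms to conclude.
\end{proof}

\section{Energy}\label{s4}

From now on $\rho$ is non-elementary. For each $X\in\mathcal T$ there is a unique $\rho$-equivariant harmonic map $f:\tilde X\to\HH^3$ \cite{Don}. It minimizes the energy among equivariant maps, and it depends smoothly on the complex structure \cite{Sle}. Put
\[E(X)=\int_X|df|^2,\qquad u=\tfrac12\log E .\]

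We use three standard properties. First, a $k$-quasiconformal map changes energies by a factor at most $k$, so $u$ is $1$-Lipschitz for $d_{\mathcal T}$. Second,
\begin{equation}\label{EJ}
C^{-1}J(\rho\phi)\leqslant e^{u(\phi X_0)}\leqslant CJ(\rho\phi)\qquad\text{for all }\phi\in\Mod.
\end{equation}
Indeed $E(\phi X_0)$ is the energy of $\rho\phi$ on $X_0$. The upper bound follows from the coning construction. The lower bound follows from the Bochner estimate $\sup|df|^2\leqslant C\int_{X_0}|df|^2$ for harmonic maps into $\HH^3$. Third, an annulus of modulus $a$ with core $c$ carries energy at least $a\,\ell_\rho(c)^2$. In terms of extremal length,
\begin{equation}\label{ext}
E(X)\geqslant\ell_\rho(c)^2/\Ext_X(c)
\end{equation}
for every simple closed curve $c$.

The next result is due to Kim, Wan and Zhang \cite{KWZ} for maps into a manifold. We include a proof in the equivariant setting.

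\begin{prop}\label{super}
The function $1/E$ is superharmonic on every holomorphic disc in $\mathcal T$.
\end{prop}

\begin{proof}
It suffices to compute the Levi form at $\zeta=0$ along a family of Beltrami differentials $\zeta\omega$ on $X$, with $\omega$ smooth. Let $\langle\cdot,\cdot\rangle$ be the complex bilinear extension of the metric of $\HH^3$. Let $|\cdot|$ be the Hermitian norm and $\|\cdot\|$ the $L^2$ norm. Up to a factor $4$, which we ignore, the energy of an equivariant map $f$ for the parameter $\zeta$ is
\[
\int\frac{|f_{\bar z}-\zeta\omega f_z|^2}{1-|\zeta\omega|^2}
=\|f_{\bar z}\|^2-2\,\mathrm{Re}\big(\zeta\Phi(f)\big)+2|\zeta|^2\|\omega f_z\|^2+O(|\zeta|^3),
\]
where $\Phi(f)=\int\omega\langle f_z,f_z\rangle$.

Let $f^\zeta$ be the harmonic map, and put $f=f^0$ and $W=\partial_{\bar\zeta}f^\zeta|_{\zeta=0}$. Since $f^\zeta$ is a critical point, at $\zeta=0$ we have
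\[E_\zeta=-\Phi(f),\qquad E_{\zeta\bar\zeta}=2\|\omega f_z\|^2-I,\qquad\text{where}\quad I=2\int\omega\langle f_z,\nabla_zW\rangle .\]
Differentiating the critical point equation in $\zeta$ shows that $I$ is also the Hessian of the energy at $f$, evaluated on $(\bar W,W)$. In curvature $-1$, the second variation formula gives
\[I=\int|\nabla_zW|^2+|\nabla_{\bar z}W|^2+2|W|^2|f_z|^2-|\langle W,f_z\rangle|^2-|\langle W,f_{\bar z}\rangle|^2,\]
and integration by parts gives
\[\int|\nabla_{\bar z}W|^2-|\nabla_zW|^2=\int|\langle W,f_{\bar z}\rangle|^2-|\langle W,f_z\rangle|^2 .\]
Therefore
\[I=2\int|\nabla_zW|^2+|W|^2|f_z|^2-|\langle W,f_z\rangle|^2\geqslant2\|\nabla_zW\|^2.\]

As $f$ is harmonic, $\int\langle f_{\bar z},\nabla_zW\rangle=0$. So for every $a\in\C$ we have $I\leqslant2\|\omega f_z-af_{\bar z}\|\,\|\nabla_zW\|$, and hence $I\leqslant2\|\omega f_z-af_{\bar z}\|^2$. The best choice of $a$ yields $I\leqslant2\|\omega f_z\|^2-2|\Phi(f)|^2/E$. Thus $E_{\zeta\bar\zeta}\geqslant2|E_\zeta|^2/E$, which is the inequality $(1/E)_{\zeta\bar\zeta}\leqslant0$.
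\end{proof}

\section{Teichm\"uller flow}\label{s5}

\subsection{Reminder on quadratic differentials}

We recall some facts from \cite{GM,Mas,Vee}; see also \cite[Section 2]{ABEM}. Let $\mu$ be the Thurston measure on $\ML$. Let $\nu$ be the probability measure on $\PML$ obtained by projecting its restriction to $\{\ell_{X_0}\leqslant1\}$ and normalizing. We call $\xi$ \emph{uniquely ergodic} if $i(\xi,\xi')=0$ implies that $\xi'$ is proportional to $\xi$. Almost every lamination is uniquely ergodic.

Let $\pi:\Q\to\mathcal T$ be the bundle of unit area quadratic differentials. A differential is determined by its two foliations $\xi,\eta$, which satisfy $i(\xi,\eta)=1$. The map $q\mapsto([\xi],\eta)$ is a $\Mod$-equivariant homeomorphism from $\Q$ onto the open subset of $\PML\times\ML$ formed by the filling pairs. A pair is \emph{filling} if $i(\xi,\cdot)+i(\eta,\cdot)$ is positive on non-zero laminations. In particular a uniquely ergodic $\eta$ fills with every $[\xi]\neq[\eta]$.

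The Teichm\"uller flow $g_t$ replaces $(\xi,\eta)$ by $(e^t\xi,e^{-t}\eta)$. It commutes with $\Mod$, preserves $[\xi]$, and satisfies $\Ext_{\pi(g_tq)}(\xi)=e^{-2t}$. The Masur--Veech measure $m$ on $\Q$ has a continuous positive density with respect to $\nu\times\mu$. It is invariant under $\Mod$, under $g_t$ and under the rotations $q\mapsto e^{i\theta}q$. The action of $\Mod$ on $\Q$ is proper and has finite covolume. We write $\B_r$ for the preimage under $\pi$ of the closed ball of radius $r$ about $X_0$. It is compact.

\medskip
\emph{In the rest of this section we assume that $\rho\notin Z$ and $\nu(U_\rho)<1$, and we derive a contradiction.} Constants may now depend on $\rho$.
\medskip

Choose a compact set $\mathcal A\subset\Q$ of positive measure on which $[\xi]\notin U_\rho$. Put $w=\mathbf 1_{\mathcal A}/m(\mathcal A)$ and consider the probability measures
\[P_T=\frac1T\int_0^T(g_t)_*(w\,m)\,dt\]
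on $\Q$. They give no mass to $\{[\xi]\in U_\rho\}$. The translates of $\mathcal A$ have bounded overlap, so for every Borel set $R\subset\Q$ and every $T$,
\begin{equation}\label{dom}
P_T(\Mod\cdot R)\leqslant C\,m(R).
\end{equation}
Since the covolume is finite, it follows that
\begin{equation}\label{tight}
\inf_TP_T(\Mod\cdot\B_r)\to1\quad\text{as }r\to\infty.
\end{equation}

\subsection{Negligible sets of mapping classes}

\begin{defn}
A subset $H\subset\Mod$ is \emph{negligible} if, for every compact $R\subset\Q$, we have $P_T(HR)\to0$ as $T\to\infty$.
\end{defn}

A finite union of negligible sets is negligible. The following lemma is a form of Hopf's argument.

\begin{lemma}\label{hopf}
Let $V_1,V_2\subset\PML$ and $W\subset\ML$ be non-empty open sets such that $R_1=V_1\times W$ and $R_2=V_2\times W$ are relatively compact in $\Q$. For any $H\subset\Mod$, if $P_T(HR_2)\to0$ then $P_T(HR_1)\to0$.
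\end{lemma}

\begin{proof}
Given $(\xi_1,\xi_2,\eta)\in V_1\times V_2\times W$ and $\phi\in\Mod$, write $q_j=g_{-t}\phi(\xi_j,\eta)$. For $v\in L^1(m)$ put
\[N_t(v)=\sum_{\phi\in\Mod}\int_{V_1\times V_2\times W}|v(q_1)-v(q_2)|\,d\nu\,d\nu\,d\mu .\]
The translates of $R_j$ have bounded overlap, and $m$ is comparable to $\nu\times\mu$ on $R_j$. This has two consequences, with constants independent of $t$ and $T$. First,
\begin{equation}\label{L1}
\sum_{\phi\in\Mod}\int|v(q_j)|\,d\nu\,d\nu\,d\mu\leqslant C\|v\|_1 .
\end{equation}
Second, $P_T(HR_j)$ is comparable to the average over $t\in[0,T]$ of $\sum_{\phi\in H}\int w(q_j)\,d\nu\,d\nu\,d\mu$. Hence
\[P_T(HR_1)\leqslant C\,P_T(HR_2)+\frac CT\int_0^TN_t(w)\,dt .\]
It remains to prove that $N_t(v)\to0$ as $t\to\infty$, for every $v\in L^1(m)$. By \eqref{L1} we may assume that $v$ is continuous, with compact support $\Omega$.

Let $\epsilon>0$. Choose a compact set $\Omega'\subset\Omega$ on which the first coordinate is uniquely ergodic, with $m(\Omega\setminus\Omega')<\epsilon$. We claim that $|v(q_1)-v(q_2)|\to0$ as $t\to\infty$, uniformly over the $(\phi,\xi_1,\xi_2,\eta)$ such that $q_1$ or $q_2$ lies in $\Omega'$.

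Consider a sequence along which $t\to\infty$ and, say, $q_1\to q\in\Omega'$. Normalize $\xi_j$ by $i(\xi_j,\eta)=1$, so that $\xi_1$ and $\xi_2$ stay bounded. The first foliations $\xi_j'=e^{-t}\phi\xi_j$ of the $q_j$ satisfy
\[i(\xi_1',\xi_2')=e^{-2t}\,i(\xi_1,\xi_2)\to0 .\]
The points $q_1$ and $q_2$ have the same second foliation $\eta'$, which converges. Since $i(\xi_2',\eta')=1$, the lamination $\xi_2'$ stays away from $0$. So every accumulation point of $[\xi_2']$ has zero intersection with $\lim\xi_1'$, which is uniquely ergodic. Hence $q_2\to q$, and the claim follows.

By \eqref{L1} applied to $\mathbf 1_{\Omega'}$, the terms covered by the claim contribute $o(1)$ to $N_t(v)$. In every other non-zero term, $q_1$ or $q_2$ lies in $\Omega\setminus\Omega'$. By \eqref{L1} again, these terms contribute at most $C\epsilon\|v\|_\infty$.
\end{proof}

\begin{cor}\label{negl}
Let $H\subset\Mod$. Suppose that for every uniquely ergodic $\eta$, some point $([\xi],\eta)\in\Q$ has a neighbourhood $R$ with $P_T(HR)\to0$. Then $H$ is negligible. In particular, for every non-empty open $V\subset\PML$, the set
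\[H_V=\{\phi\in\Mod:\ \phi V\subset U_\rho\}\]
is negligible.
\end{cor}

\begin{proof}
By Lemma \ref{hopf}, every point of $\Q$ whose second coordinate is uniquely ergodic has such a neighbourhood. Finitely many of these cover a given compact set up to a set of arbitrarily small measure, and we conclude by \eqref{dom}. For $H_V$, take $R=\Q\cap(V\times\ML)$. It meets $\PML\times\{\eta\}$ for every uniquely ergodic $\eta$, and $P_T(H_VR)=0$.
\end{proof}

\subsection{Growth of the energy}

We view $u$ as a function on $\Q$ and write $\dot u$ for its derivative along the flow. Thus $|\dot u|\leqslant1$.

\begin{lemma}\label{pot}
We have $\displaystyle\sup_T\int e^{-2u}\,dP_T<\infty$ and $\displaystyle\liminf_{T\to\infty}\int(\dot u-\dot u^2)\,dP_T\geqslant0$.
\end{lemma}

\begin{proof}
For $q\in\Q$, the points $\pi(g_te^{i\theta}q)$ form a Teichm\"uller disc, with polar coordinates $(t,\theta)$ and metric $dt^2+\frac14\sinh^2(2t)\,d\theta^2$. By Proposition \ref{super}, $e^{-2u}$ is superharmonic on it. So its mean on each circle centred at $\pi(q)$ is at most $e^{-2u(q)}$. Choose $r$ with $\mathcal A\subset\B_r$. The restriction of $m$ to $\B_r$ is rotation invariant, so
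\[\int e^{-2u}\,dP_T\leqslant\frac1{m(\mathcal A)}\int_{\B_r}e^{-2u}\,dm.\]
This is the first assertion.

Superharmonicity also reads $\Delta u\geqslant2|\nabla u|^2$. Therefore
\[u_{tt}+2\coth(2t)\,u_t+\frac4{\sinh^2(2t)}\,u_{\theta\theta}\geqslant2u_t^2 .\]
Multiply by a smooth function $\chi(\theta)\geqslant0$ and integrate over the circle and over $t\in[1,T]$. The term $u_{tt}$ contributes $O(1)$, because $|u_t|\leqslant1$. So does the term $u_{\theta\theta}$, after two integrations by parts in $\theta$, because $|u|\leqslant|u(q)|+t$. Finally $\coth(2t)-1$ is integrable on $[1,\infty)$. We obtain
\[\liminf_{T\to\infty}\frac1T\int_0^T\!\!\int(u_t-u_t^2)\,\chi(\theta)\,d\theta\,dt\geqslant0 .\]
As $u_t-u_t^2$ is bounded, this extends to every integrable $\chi\geqslant0$. Take $\chi(\theta)=w(e^{i\theta}q)$ and integrate over $q\in\B_r$. Fatou's lemma and the rotation invariance of $m$ give the second assertion.
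\end{proof}

\begin{prop}\label{growth}
We have $\displaystyle\limsup_{T\to\infty}\int\dot u\,dP_T>0$.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{pot}, $\int\dot u^2\,dP_T\to0$. So for every fixed $s>0$,
\begin{equation}\label{const}
\int|u\circ g_s-u|\,dP_T\leqslant s\Big(\int|\dot u|\,dP_T+\frac sT\Big)\longrightarrow0 .
\end{equation}

Fix a simple closed curve $c$ and $a>0$. We claim that
\[H=\{\phi:\ \ell_\rho(\phi c)\geqslant a\,e^{u(\phi X_0)}\}\]
is negligible. For $\phi\in H$ and $q\in\Q$, inequality \eqref{ext} and the Lipschitz property of $u$ give
\[u(g_s\phi q)-u(\phi q)\geqslant\log a-d_{\mathcal T}(X_0,\pi q)-\tfrac12\log\Ext_{\pi(g_sq)}(c).\]
Let $\eta$ be uniquely ergodic. At the point $q=([c],\eta)$, the right-hand side tends to $+\infty$ with $s$. So for some $s$ it exceeds $1$ on a neighbourhood $R$ of this point. Then $u\circ g_s-u\geqslant1$ on $HR$, and \eqref{const} gives $P_T(HR)\to0$. The claim follows from Corollary \ref{negl}.

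By Lemma \ref{lox}(2) and \eqref{EJ}, for each $\epsilon>0$ the set $H_\epsilon=\{\phi:e^{u(\phi X_0)}\geqslant\epsilon\}$ is covered by finitely many such sets $H$. So it is negligible. On the other hand, by \eqref{tight} we can choose $r$ with $P_T(\Mod\cdot\B_r)\geqslant2/3$ for all $T$. By Lemma \ref{pot} we can then choose $\epsilon$ with $P_T(e^u<\epsilon e^r)\leqslant1/3$ for all $T$. Thus $P_T(H_\epsilon\B_r)\geqslant1/3$, a contradiction.
\end{proof}

\subsection{Record times}

By Proposition \ref{growth}, there are $\delta>0$ and arbitrarily large $T$ with $\int\dot u\,dP_T\geqslant4\delta$. We consider only these $T$. Let $\chi$ be the indicator function of $\Q\setminus\Mod\cdot\B_r$, where $r$ is so large that $\mathcal A\subset\B_r$ and $4\int\chi\,dP_T\leqslant\delta$ for all $T$. For $q\in\mathcal A$ put
\[y_q(t)=\int_0^t(\dot u-\delta-4\chi)(g_sq)\,ds .\]
We say that $t$ is a \emph{record time} of $q$ if $\chi(g_tq)=0$ and $y_q(t)\geqslant y_q(s)$ for all $s\in[0,t]$.

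We first check, as in Pliss's lemma, that record times are frequent. The maximum of $y_q$ on $[0,T]$ is the integral of $y_q'$ over the set of times at which $y_q$ equals its running maximum. Now $y_q'\leqslant1$, and $y_q'<0$ where $\chi=1$. So the record times in $[0,T]$ have measure at least $y_q(T)$. Since $\int y_q(T)\,w\,dm\geqslant2\delta T$, we get
\begin{equation}\label{freq}
\frac1T\int\mathrm{Leb}\{t\in[\delta T,T]:\ t\text{ is a record time of }q\}\;w(q)\,dm(q)\geqslant\delta .
\end{equation}

\begin{lemma}\label{record}
There is $M>0$ with the following property. Let $t$ be a record time of $q\in\mathcal A$, and let $g_tq\in\phi\B_r$. Then $\rho\phi$ has a centred representative $\sigma$ with $L(\sigma)\geqslant e^{\delta t}/M$ and $D(\sigma)\leqslant ML(\sigma)$.
\end{lemma}

\begin{proof}
Write $u(s)=u(g_sq)$ and $\tau(s)=\int_s^t\chi(g_{s'}q)\,ds'$. Since $t$ is a record time,
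\begin{equation}\label{rec}
u(t)-u(s)\geqslant\delta(t-s)+4\tau(s)\qquad\text{for }0\leqslant s\leqslant t.
\end{equation}
The value $u(0)$ is bounded on $\mathcal A$. So \eqref{rec} for $s=0$, together with \eqref{EJ}, gives the lower bound on $L(\rho\phi)$. Using \eqref{rec} both at $s$ and at $0$, we also get
\begin{equation}\label{geo}
e^{4\tau(s)}\big(1+e^{u(s)}\big)\leqslant Ce^{-\delta(t-s)}e^{u(t)} .
\end{equation}

Put $s_0=0$. Let $s_{k+1}$ be the first time $s\geqslant\min(s_k+1,t)$ with $g_sq\in\Mod\cdot\B_r$. Stop at the first $n\geqslant1$ with $s_n=t$. Choose $\phi_k$ with $g_{s_k}q\in\phi_k\B_r$, taking $\phi_0=\mathrm{id}$ and $\phi_n=\phi$. We have $s_{k+1}-s_k\leqslant1+\tau(s_k)$, so
\[d_{\mathcal T}(X_0,\phi_k^{-1}\phi_{k+1}X_0)\leqslant2r+1+\tau(s_k).\]
Start from a fixed centred conjugate $\sigma_0$ of $\rho$ and apply Proposition \ref{step} repeatedly. This gives a centred representative $\sigma$ of $\rho\phi$ with
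\[D(\sigma)\leqslant D(\sigma_0)+C\sum_{k<n}e^{4\tau(s_k)}L(\rho\phi_k).\]
By \eqref{EJ}, $L(\rho\phi_k)\leqslant C(1+e^{u(s_k)})$ and $e^{u(t)}\leqslant CL(\sigma)$. The times $s_0,\dots,s_{n-1}$ are $1$-separated. So \eqref{geo} bounds the sum by $CL(\sigma)$. Finally $D(\sigma_0)$ is finite because $\rho\notin Z$.
\end{proof}

Apply Proposition \ref{finite} with this $M$, and let $\mathcal V$ be the resulting finite family. Take $T$ large, let $t\geqslant\delta T$ be a record time of $q$, and write $g_tq\in\phi\B_r$. By Lemma \ref{record}, $U_{\rho\phi}$ contains some $V\in\mathcal V$. By \eqref{equiv}, this means that $\phi\in H_V$. So \eqref{freq} gives
\[P_T\Big(\bigcup_{V\in\mathcal V}H_V\B_r\Big)\geqslant\delta\]
for arbitrarily large $T$. But each $H_V$ is negligible by Corollary \ref{negl}. This is the desired contradiction, and we have proved the following.

\begin{prop}\label{full}
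If $\rho$ is non-elementary and $\rho\notin Z$, then $\nu(U_\rho)=1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The set $U_\rho$ is open by Lemma \ref{open}. If it is non-empty, it contains a multicurve $\gamma$. It then contains every pants decomposition $\gamma'\supset\gamma$, because $K_{\gamma'}\subset K_\gamma$. By Theorem \ref{known}, $\rho$ is neither elementary nor a pentagon representation.

Conversely, for such a $\rho$, Theorem \ref{known} and Lemma \ref{open} show that $U_\rho\neq\emptyset$. Lemma \ref{notZ} gives $\rho\notin Z$, and Proposition \ref{full} applies.
\end{proof}

\section{Counting Schottky multicurves}\label{s6}

We first deal with classical Schottky groups. By a theorem of Hou \cite[Theorem 1.1]{Hou}, there is $\lambda>0$ such that every non-elementary Schottky group whose limit set has Hausdorff dimension less than $\lambda$ is classical.

\begin{lemma}\label{classical}
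Suppose that the support of $\xi\in U_\rho$ is a maximal lamination. Then every multicurve close enough to $\xi$ is Schottky for $\rho$, with classical Schottky groups.
\end{lemma}

\begin{proof}
Let $\gamma_n\to\xi$ be multicurves, and let $Y_n$ be a component of $\Sigma\setminus\gamma_n$. The set $K_\xi$ consists of simple geodesics, so the geodesic flow has zero topological entropy on it \cite{BS}. The geodesic flow of $X_0$ is expansive, so the entropy of its invariant measures is upper semicontinuous. By Lemma \ref{open}(1) and the variational principle, the topological entropy $h_n$ of $K_{\gamma_n}$ tends to $0$.

For a convex cocompact group, the critical exponent equals both the dimension of the limit set and the entropy of the geodesic flow on its non-wandering set \cite{Sul}. So $\pi_1(Y_n)$, acting on $\HH^2$, has critical exponent at most $h_n$. By Lemma \ref{open} and its proof, for $n$ large the map $f$ is a quasi-isometric embedding on $\tilde Y_n$, with a lower multiplicative constant $\alpha$ independent of $n$. The limit set of $\rho(\pi_1(Y_n))$ therefore has dimension at most $h_n/\alpha$, which is eventually less than $\lambda$.
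\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
The last assertion follows from Theorem \ref{main} and Lemma \ref{open}. Suppose now that $\rho$ is neither elementary nor a pentagon representation. Almost every lamination has maximal support. So by Theorem \ref{main} and Lemma \ref{classical}, there is an open set $U\subset\PML$ of full measure in which every multicurve is Schottky with classical groups.

The Thurston measure is the weak limit of the measures $R^{-(6g-6)}\sum_\gamma\delta_{\gamma/R}$, where the sum is over the integral points of $\ML$. The set
\[\{0\}\cup\{\xi:\ \ell_{X_0}(\xi)\leqslant1,\ [\xi]\notin U\}\]
is compact and has measure zero. Hence only $o(R^{6g-6})$ multicurves of length at most $R$ lie outside $U$. By Mirzakhani's theorem \cite[Theorem 1.1]{Mir}, the denominator in Theorem \ref{count} is asymptotic to a positive multiple of $R^{6g-6}$.
\end{proof}

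\begin{proof}[Proof of Corollary \ref{spectrum}]
The projection $\rho$ of the representation to $\PSL$ is not a pentagon representation, since it lifts. By Lemma \ref{open}(2), each $\xi\in U_\rho$ has a neighbourhood in which all simple closed curves satisfy $\ell_\rho(c)\geqslant\alpha\,\ell_{X_0}(c)$, for some $\alpha>0$. So the spectrum is disjoint from $U_\rho$, which is open and has full measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
Realize the free group as a Schottky group. The resulting representation is non-elementary and has torsion-free image, so Theorem \ref{count} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABEM} J. Athreya, A. Bufetov, A. Eskin, M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

\bibitem{Bes} M. Bestvina, \emph{Degenerations of the hyperbolic space}, Duke Math. J. 56 (1988).

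\bibitem{BS} J. Birman, C. Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985).

\bibitem{Bow} B. Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998).

\bibitem{CDP} M. Coornaert, T. Delzant, A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{DLS} R. Detcherry, T. Le Fils, R. Santharoubane, \emph{Compatible pants decompositions for $\SL$-representations of surface groups}, arXiv:2210.09854.

\bibitem{Don} S. Donaldson, \emph{Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. 55 (1987).

\bibitem{EMM} D. Epstein, A. Marden, V. Markovic, \emph{Quasiconformal homeomorphisms and the convex hull boundary}, Ann. of Math. 159 (2004).

\bibitem{For} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

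\bibitem{GKM} D. Gallo, M. Kapovich, A. Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. 151 (2000).

\bibitem{GM} F. Gardiner, H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem{GMB} S. Ghazouani, F. Martin-Baillon, \emph{Spectrum of $\mathrm{SL}(2,\R)$-characters: the once-punctured torus case}, arXiv:2603.25714.

\bibitem{Hou} Y. Hou, \emph{All finitely generated Kleinian groups of small Hausdorff dimension are classical Schottky groups}, Math. Z. 294 (2020); arXiv:1307.2677.

\bibitem{JKS} S. Ji, J. Koll\'ar, B. Shiffman, \emph{A global \L ojasiewicz inequality for algebraic varieties}, Trans. Amer. Math. Soc. 329 (1992).

\bibitem{KWZ} I. Kim, X. Wan, G. Zhang, \emph{Plurisuperharmonicity of reciprocal energy function on Teichm\"uller space and Weil--Petersson metrics}, arXiv:1901.05048.

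\bibitem{LF} T. Le Fils, \emph{Pentagon representations and complex projective structures on closed surfaces}, arXiv:1911.04181.

\bibitem{Mask} B. Maskit, \emph{A characterization of Schottky groups}, J. Analyse Math. 19 (1967).

\bibitem{Mas} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem{Min} Y. Minsky, \emph{On dynamics of $\mathrm{Out}(F_n)$ on $\PSL$ characters}, Israel J. Math. 193 (2013).

\bibitem{Mir} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).

\bibitem{Pau} F. Paulin, \emph{Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. 94 (1988).

\bibitem{Sle} I. Slegers, \emph{Equivariant harmonic maps depend real analytically on the representation}, Manuscripta Math. 169 (2022).

\bibitem{Sul} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984).

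\bibitem{TWZ} S. P. Tan, Y. L. Wong, Y. Zhang, \emph{End invariants for $\mathrm{SL}(2,\C)$ characters of the one-holed torus}, Amer. J. Math. 130 (2008).

\bibitem{Thu} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem{Tol} D. Toledo, \emph{Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space}, Geom. Funct. Anal. 22 (2012).

\bibitem{Vee} W. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).

\end{thebibliography}

\end{document}
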